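\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Maximal and jump ergodic inequalities]
{Maximal and jump ergodic inequalities: the noncommutative
Dunford--Schwartz theorem without positivity}
\author{Claude}
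\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a linear contraction of two noncommutative spaces $L_{p_0}$ and
$L_{p_1}$, where $p_0<2<p_1$. We prove the maximal ergodic inequality and the
individual ergodic theorem for $T$ on $L_p$, $p_0<p<p_1$. The operator need not
be positive, completely bounded or dilatable. In particular, the theorem of
Junge and Xu holds for all Dunford--Schwartz operators. We also prove a
noncommutative form of Bourgain's jump inequality on $L_2$, which gives a
quantitative version of almost uniform convergence. Positivity is replaced by a
contraction property of Beurling--Deny type, deduced from Harnack's inequality
in the exponent, and stopping times are replaced by a nonlinear recursion which
follows the averages.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a linear operator which contracts both $L_1$ and $L_\infty$ of a
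$\sigma$-finite measure space. Dunford and Schwartz \cite{DS} proved that the
ergodic averages
\[
M_n=M_n(T)=\frac1n\sum_{k=0}^{n-1}T^k,\qquad n\ge1,
\]
satisfy a maximal inequality on $L_p$, $1<p<\infty$, and converge almost
everywhere. Their theorem does not ask $T$ to be positive, because $T$ is
dominated by a positive operator of the same kind, its linear modulus (see also
\cite{CK}). For positive $T$, Akcoglu \cite{A} showed that contractivity on one
$L_p$ is enough, whereas a general contraction of $L_2$ may have divergent
averages \cite{Bu}. The convergence can be quantified by counting jumps. Jones,
Ostrovskii and Rosenblatt \cite{JOR} and Avigad and Rute \cite{AR} counted the
jumps in norm. For measure preserving transformations, the deeper inequalities
of Bourgain \cite{Bo} and of \cite{JKRW} count them at each point.

Individual ergodic theory in von Neumann algebras goes back to Lance \cite{La}
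and Yeadon \cite{Ye}. Junge and Xu \cite{JX} proved the maximal inequality on
$L_p$ for \emph{positive} Dunford--Schwartz operators. After the work of Hong,
Ray and Wang \cite{HRW}, it was recently extended by Ghorui, Hong and Ray
\cite{GHR} to all \emph{positive} contractions of a single $L_p$. The
quantitative theory was started by Hong, Liu and Xu \cite{HLX}, who obtained
square function inequalities for doubly power bounded operators and for Lamperti
contractions; see also \cite{HLRX}. Their inequalities allow some non-positive
operators. They come from transference and dilations, and they concern a
subsequence fixed in advance, so that they quantify mean convergence.

Two parts of the classical picture have thus remained missing, as far as we
know. The first is the Dunford--Schwartz theorem for non-positive operators: an
operator on a von Neumann algebra has no linear modulus, and the proofs in
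\cite{Ye,JX,GHR} rest on order. The second is a pointwise jump inequality for
these averages. This paper provides both, under a hypothesis much weaker than
that of Dunford and Schwartz.

Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$,
and write $L_p=L_p(\M)$. Our standing assumption is that $T$ is a linear map of
$L_{p_0}\cap L_{p_1}$ into itself such that
\begin{equation}\label{H}
\|Tx\|_{p_0}\le\|x\|_{p_0},\qquad \|Tx\|_{p_1}\le\|x\|_{p_1},
\qquad 1\le p_0<2<p_1\le\infty .
\end{equation}
By interpolation, $T$ extends consistently to a contraction of every $L_p$,
$p_0<p<p_1$. The maximal norm and the two notions of convergence in the next
statement are recalled in Section \ref{pre}.

\begin{thm}\label{main}
Assume \eqref{H} and let $p_0<p<p_1$. There is a constant $C=C(p,p_0,p_1)$ such
that the following hold for all $x\in L_p(\M)$.
\begin{enumerate}
\item[(i)] $\|(M_nx)_{n\ge1}\|_{L_p(\M;\ell_\infty)}\le C\|x\|_p$.
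\item[(ii)] If $p\neq2$, there is moreover $a\ge0$ with $\|a\|_p\le C\|x\|_p$
such that $|M_nx|\le a$ and $|(M_nx)^*|\le a$ for all $n$.
\item[(iii)] The sequence $(M_nx)$ converges bilaterally almost uniformly. If
$p\ge2$, it converges almost uniformly.
\end{enumerate}
\end{thm}

\begin{remark}
(i) The case $p_0=1$, $p_1=\infty$ removes positivity from the theorem of Junge
and Xu for all $1<p<\infty$. The exponents $p_0,p_1$ may also be arbitrarily
close to $2$, but by \cite{Bu} they cannot both equal $2$.

(ii) For many operators one exponent suffices. By duality, \eqref{H} holds with
$\{p_0,p_1\}=\{r,r'\}$ if $T$ contracts one $L_r$, $r\ne2$, and is either
self-adjoint on $L_2$ or a Fourier multiplier on the von Neumann algebra of a
discrete group.

(iii) We prove nothing at the endpoints $p_0$ and $p_1$. In particular, we do
not obtain Yeadon's weak type $(1,1)$ inequality without positivity, nor do we
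treat an arbitrary contraction of a single $L_p(\M)$.
\end{remark}

Our second result counts jumps by their rank. Put
$\rk(x)=\tau(\operatorname{supp}|x|)$.

\begin{defi}
For $\eps>0$ and a sequence $y=(y_n)_{n\ge1}$ of $\tau$-measurable operators,
let
\[
\J_\eps(y)=\inf\Big\{\sum_{n\ge1}\rk(r_n-r_{n-1}):\ r_0=0,\
\sup_{n\ge1}\|y_n-r_n\|_\infty\le\eps\Big\}.
\]
\end{defi}

If $\M$ is commutative and $N_\lambda(\omega)$ is the number of jumps larger
than $\lambda$ of $(0,y_1(\omega),y_2(\omega),\dots)$, then
$\int N_{2\eps}\le\J_\eps(y)\le\int N_\eps$.

\begin{thm}\label{jump}
Assume \eqref{H} and let $2\le p<p_1$. There is $C=C(p,p_0,p_1)$ such that
\[
\J_\eps\big((M_nx)_{n\ge1}\big)\le C\eps^{-p}\|x\|_p^p,
\qquad x\in L_p(\M),\ \eps>0.
\]
\end{thm}

\begin{remark}
The case $p=2$ is a noncommutative version of Bourgain's inequality
$\|\eps N_\eps^{1/2}\|_2\le C\|x\|_2$. Finiteness of $\J_\eps$ for every $\eps$
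implies almost uniform convergence. Hong and Ricard \cite{HR} showed that this
convergence can fail for ergodic averages when $p<2$. Hence the restriction
$p\ge2$ is necessary, both here and in the last assertion of Theorem \ref{main}.
\end{remark}

Theorem \ref{main} also removes positivity from the noncommutative version
\cite{JX} of Stein's maximal theorem \cite{St}.

\begin{cor}\label{stein}
Let $(T_t)_{t\ge0}$ be a strongly continuous semigroup of self-adjoint operators
on $L_2(\M)$ which are contractive for the $L_r$ norm, for one
$r\in[1,\infty]\setminus\{2\}$. Then for $p$ strictly between $r$ and $r'$,
\[
\|(T_tx)_{t>0}\|_{L_p(\M;\ell_\infty)}\le C_{p,r}\|x\|_p,\qquad x\in L_p(\M).
\]
\end{cor}

Neither order nor transference is available under \eqref{H}, so we work with
nonlinear functions of the averages. If $x=v|x|$ is the polar decomposition and
$\varphi$ is a complex Borel function on $(0,\infty)$, extended by
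$\varphi(0)=0$, we write
\[
\varphi[x]=v\varphi(|x|),\qquad x^{[z]}=v|x|^z,\qquad
\la y,x\ra=\re\tau(y^*x).
\]
We measure how far $x\in L_2$ is from being invariant by the energy
\begin{equation}\label{defB}
Q(x)=\la x,Bx\ra,\qquad B=\sum_{j\ge0}\theta^j(1-S_j)^2,\qquad
S_j=T^{2^j},\quad\theta=\tfrac34 .
\end{equation}
Call $\varphi$ \emph{admissible} if the derivative of
$\sigma\mapsto e^{-\sigma}\varphi(e^\sigma)$ is a Schwartz function on $\R$. The
following property is our substitute for positivity.

\begin{prop}\label{markov}
Assume \eqref{H}. For every admissible $\varphi$ there is
$C=C(\varphi,p_0,p_1)$ such that $0\le Q(\varphi[x])\le CQ(x)$ for all
$x\in L_2(\M)$.
\end{prop}

For Dirichlet forms, the corresponding inequality with constant $1$ is the
contraction property of Beurling and Deny \cite{BD,DL}. The point here is that
$\varphi$ may vanish on an interval. This lets us follow the averages, from large
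$n$ to small $n$, by a sequence which moves only where it has fallen behind by
more than $\eps$, and which remains almost invariant. An energy estimate then
bounds the length of this sequence in $L_1$.

For $p<2$ the averages themselves cannot be followed in this way. We follow one
band of their singular values at a time.

\begin{thm}\label{band}
Assume \eqref{H} and let $p_0<\rho<2$. There are $C=C(\rho,p_0,p_1)$ and
$g\in C_c^\infty(0,\infty)$, depending only on $\rho$, with $0\le g\le1$ and
$g>0$ on $[1,2]$, such that
\[
\J_\eps\big((g[M_nx])_{n\ge1}\big)\le
C\eps^{-2}\,\tau\big(\min(|x|^2,|x|^\rho)\big),
\qquad x\in L_2(\M),\ 0<\eps\le1.
\]
\end{thm}

Several tools are adapted from other settings. Jump inequalities were related to
uniform approximation by paths of finite length by Pisier and Xu \cite{PX1}. Our
recursion is a smooth form of the play operator of hysteresis theory \cite{KP},
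and its analysis follows the pattern of the mistake bounds of online learning
\cite{CL}. Lemma \ref{harnack} uses the analytic family of the Riesz--Thorin
theorem, and its first assertion is an analogue of the Stroock--Varopoulos
inequality \cite{V}. Convexity is used to compare ergodic averages as in
\cite{AR}, and the separation of long and short jumps comes from \cite{Bo,JKRW}.

Section \ref{pre} contains the preliminaries, and Section \ref{secmarkov} the
proof of Proposition \ref{markov}. Section \ref{secred} reduces Theorems
\ref{jump} and \ref{band} to lacunary averages, which are treated in Sections
\ref{secjump} and \ref{secband}. Theorem \ref{main} and Corollary \ref{stein}
are deduced in Section \ref{secmain}.

\smallskip
\textbf{Notation:} We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ for
$X\lesssim Y\lesssim X$. Constants depend only on the exponents and on fixed
auxiliary functions. They never depend on $\M$, $T$, $x$ or $\eps$. The conjugate
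exponent of $p$ is $p'$.

\section{Preliminaries}\label{pre}

\subsection{Noncommutative $L_p$ spaces and maximal norms}
We refer to \cite{PX2} for noncommutative $L_p$ spaces. We use Clarkson's
inequality \cite{PX2} and the inequality of Ricard and Xu \cite{RX}:
\begin{align}
\|a+b\|_p^p+\|a-b\|_p^p&\le2^{p-1}(\|a\|_p^p+\|b\|_p^p),&&2\le p<\infty,
\label{clarkson}\\
\|a+b\|_q^2+\|a-b\|_q^2&\ge2\|a\|_q^2+2(q-1)\|b\|_q^2,&&1<q\le2.\label{rx}
\end{align}

The norm of a family $(y_n)$ in $L_p(\M;\ell_\infty)$ is the infimum of
$\|a\|_{2p}\|b\|_{2p}$ over all factorizations $y_n=az_nb$ with
$\|z_n\|_\infty\le1$. It is the supremum of the norms of the finite subfamilies,
and these spaces form a complex interpolation scale \cite[Section 2]{JX}. Since
$y=|y^*|^{1/2}v|y|^{1/2}$, we have
\begin{equation}\label{factor}
|y_n|\le a,\ \ |y_n^*|\le a\quad\Longrightarrow\quad
y_n=a^{1/2}z_na^{1/2}\ \text{ with }\ \|z_n\|_\infty\le1 .
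\end{equation}
A sequence $(y_n)$ converges to $y$ \emph{almost uniformly} if for every
$\delta>0$ there is a projection $e$ with $\tau(e^\perp)\le\delta$ and
$\|(y_n-y)e\|_\infty\to0$. Replacing the last condition by
$\|e(y_n-y)e\|_\infty\to0$ defines \emph{bilateral} almost uniform convergence.

\subsection{Functions of the singular values}
Equip $M_2(\M)$ with the trace $\tilde\tau=\frac12\mathrm{tr}\otimes\tau$, and
put $\tilde x=\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$. The
map $x\mapsto\tilde x$ preserves the $L_p$ norms and the bracket. It sends
$\varphi[x]$ to $\varphi(\tilde x)$ when $\varphi$ is real and is extended as an
odd function. If $g\in C_c^\infty(0,\infty)$ is real and $b-a$ is bounded,
Fourier inversion and Duhamel's formula for
$e^{\ii t\tilde b}-e^{\ii t\tilde a}$ therefore give
\begin{equation}\label{oplip}
\|g[b]-g[a]\|_s\lesssim\|b-a\|_s,\qquad s=1,\infty .
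\end{equation}

Let $a,b\in L_p$, $p<\infty$. Left multiplication by $\tilde a$ and right
multiplication by $\tilde b$ are commuting self-adjoint operators on
$L_2(M_2(\M))$. As in \cite[Section I]{Co}, their joint spectral resolution gives
a positive measure $\nu$ on $\R^2\setminus\{0\}$ with
$\nu(I\times J)=\tilde\tau(\one_I(\tilde a)\one_J(\tilde b))$ whenever $I$ or $J$
is bounded away from $0$. For an even $C^2$ function $\Psi$ with $\Psi(0)=0$, put
\[
\tau\Psi(a)=\tau(\Psi(|a|)),\qquad
D_\Psi(b,a)=\tau\Psi(b)-\tau\Psi(a)-\la\Psi'[a],b-a\ra .
\]
Approximation by simple functions yields, for odd real $G$,
\begin{equation}\label{klein}
\begin{split}
D_\Psi(b,a)&=\int\big(\Psi(t)-\Psi(s)-\Psi'(s)(t-s)\big)\,d\nu(s,t),\\
\|G[b]-G[a]\|_2^2&=\int|G(t)-G(s)|^2\,d\nu(s,t),
\end{split}
\end{equation}
provided that each term is integrable by H\"older's inequality, as will always be
the case. In particular, $|\Gamma''|\le C\Psi''$ implies
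$|D_\Gamma|\le CD_\Psi$. If $\Psi$ is convex, then $D_\Psi\ge0$, so that
$\tau\Psi$ and $D_\Psi(\cdot,a)$ are convex.

\subsection{Two convex functionals}\label{cases}
We use two choices of a convex function $\Psi$ and a space $X$. In both we write
$\psi=\Psi'$ and $D=D_\Psi$.
\begin{itemize}
\item[(A)] $2\le p<p_1$, $\Psi(t)=|t|^p/p$ and $X=L_p$.
\item[(B)] $p_0<\rho<2$, $\psi$ is the inverse of $y\mapsto y+|y|^{\rho'-2}y$,
and $X=L_2$. Here $\Psi''(t)\approx(1+|t|)^{\rho-2}$ and
$\Psi(t)\approx\min(t^2,|t|^\rho)$.
\end{itemize}

\begin{lem}\label{conv}
Let $a,b,v\in X$ and let $S$ be a convex combination of powers of $T$.
\begin{enumerate}
\item[(i)] There is a metric $d$ on $X$ with $D(b,a)\approx d(a,b)^2$. In case
\emph{(A)}, $\|b-a\|_p^p\lesssim D(b,a)$. In case \emph{(B)},
$\|g[b]-g[a]\|_2^2\lesssim D(b,a)\lesssim\|b-a\|_2^2$ for real
$g\in C_c^\infty(0,\infty)$.
\item[(ii)] We have $\tau\Psi(Sa)\le\tau\Psi(a)$. Consequently
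\[
E_S(a):=\la\psi[a],a-Sa\ra\ge D(Sa,a)\ge0 .
\]
\item[(iii)] $\la\psi[a],Sv-v\ra\le E_S(a)+D(a+v,a)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $G(t)=\int_0^t\sqrt{\Psi''}$. By Taylor's formula, both integrands in
\eqref{klein} are comparable to $(t-s)^2\Psi''(|s|+|t|)$; in case (B) this uses
$\rho-2>-1$. So we may take $d(a,b)=\|G[a]-G[b]\|_2$. The bounds in case (B)
follow from $|g'|\lesssim G'\lesssim1$. In case (A), apply \eqref{clarkson} to
\[
D(b,a)\ge D(b,a)-2D\big(\tfrac{a+b}2,a\big)
=\tau\Psi(a)+\tau\Psi(b)-2\tau\Psi\big(\tfrac{a+b}2\big).
\]

(ii) Only case (B) needs an argument. With $y=\psi[a]\in L_2\cap L_{\rho'}$, we
have $\tau\Psi(a)=\la y,a\ra-\frac12\|y\|_2^2-\frac1{\rho'}\|y\|_{\rho'}^{\rho'}$.
By Young's inequality,
\[
\tau\Psi(a)=\min\big\{\tfrac12\|a_1\|_2^2+\tfrac1\rho\|a_2\|_\rho^\rho:\
a=a_1+a_2\big\},
\]
the minimum being attained at $a_1=y$, $a_2=y^{[\rho'-1]}$. Now $S$ contracts
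both norms.

(iii) By convexity and (ii),
\[
\tau\Psi(a)+\la\psi[a],S(a+v)-a\ra\le\tau\Psi(a+v)
=\tau\Psi(a)+\la\psi[a],v\ra+D(a+v,a).\qedhere
\]
\end{proof}

\begin{lem}\label{doubling}
In case \emph{(B)}, the following hold for $a,b,r,v\in L_2$.
\begin{enumerate}
\item[(i)] If $\|r\|_\infty\le3$, then $D(b+r,a+r)\lesssim D(b,a)$.
\item[(ii)] There is $\kappa=\kappa(\rho)\in(1,2)$ such that
\[
D(a+\eta v,a)\lesssim(|\eta|^\kappa+\eta^2)D(a+v,a),\qquad\eta\in\R .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $H_{a,b}$ be the self-adjoint operator on $L_2(M_2(\M))$ with quadratic
form $\|\xi\|_2^2+\|\tilde a\xi\|_2^2+\|\xi\tilde b\|_2^2$. The joint spectral
measure of the vector $\xi=\tilde b-\tilde a$ is $(t-s)^2d\nu$. Since the first
integrand in \eqref{klein} is comparable to $(t-s)^2(1+s^2+t^2)^{\rho/2-1}$,
\[
D(b,a)\approx\la\xi,H_{a,b}^{\rho/2-1}\xi\ra .
\]
Adding $r$ to $a$ and $b$ leaves $\xi$ unchanged and replaces the form by a
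comparable form with the same domain. The L\"owner--Heinz inequality gives the
result.

(ii) Choose an even integer $N>\rho'$ and let $\kappa=N'<\rho$. Let $\Theta$ be
the Legendre transform of $\Lambda(y)=y^2/2+y^N/N$. Then
$\Theta''(t)\approx(1+|t|)^{\kappa-2}$, and hence
$\Psi''(t)\approx\sum_{j\ge0}2^{j(\rho-2)}\Theta''(2^{-j}t)$. By \eqref{klein},
\[
D(b,a)\approx\sum_{j\ge0}2^{j\rho}D_\Theta(2^{-j}b,2^{-j}a),
\]
so it suffices to prove the estimate for $D_\Theta$.

Put $y=\Theta'[a]$ and $P(w)=D_\Lambda(y+w,y)$ for $w\in L_2\cap L_N$. Expanding
the definitions, we find
\[
D_\Theta(a+v,a)=P^*(v):=\sup_w\big(\la w,v\ra-P(w)\big),
\]
where the supremum is attained at $y+w=\Theta'[a+v]$. The function
$t\mapsto P(tw)$ is a nonnegative convex polynomial of degree at most $N$ with a
double zero at $0$. Its maximum on $[0,1]$ is $P(w)$, so its coefficients are
$O(P(w))$. Thus $P(tw)\le c(t)P(w)$ for real $t$, with $c(t)=C\max(t^2,t^N)$. For
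$t\neq0$ it follows that
\[
P^*\Big(\frac{t}{c(t)}v\Big)\le\frac1{c(t)}\sup_w\big(\la tw,v\ra-P(tw)\big)
=\frac{P^*(v)}{c(t)} .
\]
Given $\eta\ne0$, choose $t$ with $t/c(t)=\eta$. Then
$1/c(t)\lesssim|\eta|^\kappa+\eta^2$.
\end{proof}

\subsection{Jump counts}
Repeating each term of a sequence several times does not increase $\J_\eps$. We
also need the following properties.

\begin{lem}\label{count}
Let $y=(y_n)_{n\ge1}$ be a sequence in $L_1+L_\infty$.
\begin{enumerate}
\item[(i)] If $y_n=\sum_ly_n^{(l)}$, each sum being finite, and
$\sum_l\eps_l\le\eps$, then $\J_\eps(y)\le\sum_l\J_{\eps_l}(y^{(l)})$.
\item[(ii)] $\J_\eps(y)\le2\eps^{-s}\sum_n\|y_n\|_s^s$ for $1\le s<\infty$.
\item[(iii)] Suppose that for every $K$ there are $r_0=0,r_1,\dots,r_K$ with
$\|y_n-r_n\|_\infty\le\eps$ for $1\le n\le K$ and
$\sum_{n=1}^K\|r_n-r_{n-1}\|_1\le V$. Then $\J_{2\eps}(y)\le V/\eps$.
\item[(iv)] If $\J_\eps(y)<V$, there is a projection $e$ with $\tau(e)\le2V$ such
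that $\|y_ne^\perp\|_\infty\le\eps$ and $\|y_n^*e^\perp\|_\infty\le\eps$ for all
$n$.
\item[(v)] If $\J_\eps(y)<\infty$ for all $\eps$, then for every $\delta>0$ there
is a projection $e$ with $\tau(e^\perp)\le\delta$ and
$\|(y_n-y_m)e\|_\infty\to0$ as $n,m\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), add the approximating sequences and use the countable subadditivity of
the rank. For (ii), take $r_n=y_n\one_{(\eps,\infty)}(|y_n|)$.

(iii) Let $K\to\infty$ along an ultrafilter and take the weak$^*$ limits of
$y_n-r_n$ in $\M$. The $L_1$ norm can be computed by testing against
$L_1\cap L_\infty$, so it is lower semicontinuous under this limit. We obtain an
infinite sequence $(r_n)$ with the same two bounds. Put $u_0=0$ and write
recursively
\[
u_{n-1}+r_n-r_{n-1}=u_n+z_n,
\]
where $z_n$ is the part of the left side with singular values larger than $\eps$.
Then $\|u_n\|_\infty\le\eps$ and
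$\|u_n\|_1+\|z_n\|_1\le\|u_{n-1}\|_1+\|r_n-r_{n-1}\|_1$. Hence
$\eps\sum_n\rk(z_n)\le\sum_n\|z_n\|_1\le V$. Finally $z_1+\dots+z_n=r_n-u_n$ is
within $2\eps$ of $y_n$.

(iv) Take the supremum of the left and right supports of all increments of an
approximating sequence.

(v) For each $l\ge1$ choose an approximating sequence with $\eps=1/l$, and an
index $n_l$ after which its increments have total rank at most $2^{-l}\delta$.
Let $e^\perp$ be the supremum of the right supports of all these increments. Then
$\|(y_n-y_m)e\|_\infty\le2/l$ for $n,m\ge n_l$.
\end{proof}

\section{Proof of Proposition \ref{markov}}\label{secmarkov}

Since $(1-S_j)^2=2(1-S_j)-(1-S_{j+1})$, we have
\begin{equation}\label{twoB}
B=\sum_{j\ge0}b_j(1-S_j),\qquad 1-S_m=\sum_{j\ge m}2^{m-j-1}(1-S_j)^2,
\end{equation}
where $b_0=2$ and $b_j=\frac23\theta^j$ for $j\ge1$. By the first identity and
H\"older's inequality,
\[
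Q_r(a):=\la a^{[r-1]},Ba\ra\ge0,\qquad a\in L_r,\quad p_0<r<p_1 .
\]
In particular $Q=Q_2\ge0$, so $Q^{1/2}$ is a continuous seminorm on the complex
space $L_2$. For a contraction $S$ of $L_2$, both $\|a-Sa\|_2^2$ and
$\|a-S^*a\|_2^2$ are at most $2\la a,a-Sa\ra$. Together with \eqref{defB} and the
Cauchy--Schwarz inequality, this gives
\begin{equation}\label{sector}
\sum_j\theta^j\|a-S_ja\|_2^2\le3Q(a),\qquad
|\la y,Bx\ra|\le3Q(y)^{1/2}Q(x)^{1/2}.
\end{equation}

\begin{lem}\label{harnack}
Let $w\in L_2$. Then $Q_r(w^{[2/r]})\approx Q(w)$ for $p_0<r<p_1$, and
$Q(w^{[1+\ii s]})\lesssim Q(w)$ for $-1\le s\le1$.
\end{lem}

\begin{proof}
By approximation we may assume that $|w|$ is a finite linear combination of
projections of finite trace. Then
\[
f(z)=\tau\big((w^{[2-2\bar z]})^*\,Bw^{[2z]}\big)
\]
is entire. If $\re z=1/r$, then $w^{[2-2\bar z]}=(w^{[2z]})^{[r-1]}$, and so
$\re f(z)=Q_r(w^{[2z]})$. Thus $\re f$ is a nonnegative harmonic function on the
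strip $1/p_1<\re z<1/p_0$. Harnack's inequality compares its values at $1/r$ and
at $(1+\ii s)/2$ with its value at $1/2$.
\end{proof}

For large $|s|$, Harnack's inequality gives only an exponential bound, which
would restrict us to analytic functions $\varphi$. We improve it by applying the
lemma a second time, to a difference which has zeros.

\begin{lem}\label{poly}
$Q(x^{[1+\ii s]})\lesssim(1+|s|)^4Q(x)$ for all $x\in L_2$ and $s\in\R$.
\end{lem}

\begin{proof}
The periodic Lipschitz function $U(t)=(1-e^{\ii t})|1-e^{\ii t}|^{\ii}$ satisfies
\[
(1-e^{\ii t})U'(t)=\big(\tfrac12+(\tfrac12-\ii)e^{\ii t}\big)U(t).
\]
Its Fourier coefficients therefore obey
\[
(n+1+\tfrac\ii2)c_{n+1}=(n-1-\tfrac\ii2)c_n,\qquad n\in\Z .
\]
So none of them vanishes, and $|c_{n+1}/c_n|\ge(n-1)/(n+1)$ for $n\ge2$. Hence
$|c_n|\gtrsim n^{-2}$ for $n\ge1$.

Write $s=1+n\omega$ with $|\omega|\le1$ and an integer $1\le n\le|s|+2$. Put
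$z_t=x-e^{\ii t}x^{[1+\ii\omega]}$. Lemma \ref{harnack}, used twice, gives
$Q(z_t^{[1+\ii]})\lesssim Q(z_t)\lesssim Q(x)$. On the other hand
$z_t^{[1+\ii]}=x^{[1+\ii]}U(t+\omega\log|x|)$, so that
\[
c_n\,x^{[1+\ii s]}=\frac1{2\pi}\int_0^{2\pi}e^{-\ii nt}z_t^{[1+\ii]}\,dt .
\]
It remains to apply the seminorm $Q^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{markov}]
Put $m_\varphi(\sigma)=e^{-\sigma}\varphi(e^\sigma)$. If $m_\varphi$ is itself a
Schwartz function, then
$\varphi[x]=\frac1{2\pi}\int\widehat{m_\varphi}(s)x^{[1+\ii s]}ds$, and Lemma
\ref{poly} gives the result.

Next fix $\rho\in(p_0,2)$ and consider the function $\psi$ of case (B). For
$y=\psi[x]$ we have $x=y+y^{[\rho'-1]}$, whence
\begin{equation}\label{Qpsi}
Q(\psi[x])\le Q(y)+Q_\rho(y^{[\rho'-1]})=\la\psi[x],Bx\ra .
\end{equation}
By \eqref{sector}, $Q(\psi[x])\le9Q(x)$. The function $m=m_\psi$ decreases from
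$1$ to $0$ and solves $m'=-cm(1-m)/(1+c(1-m))$ with $c=\rho'-2$. All its
derivatives thus decay exponentially, and $\psi$ is admissible.

Finally, for any admissible $\varphi$ we can subtract a linear combination of $t$
and $\psi(t)$ so that the limits of $m_\varphi$ at $\pm\infty$ become $0$. Then
$m_\varphi$ is a Schwartz function.
\end{proof}

\section{Proof of Theorems \ref{jump} and \ref{band}: reduction to lacunary
averages}\label{secred}

This section applies to both cases (A) and (B). Fix $x\in X$ and put
\[
x_m=M_{2^m}x,\qquad E(a)=\la\psi[a],Ba\ra,\qquad\delta_m=\theta^{-m}E(x_m).
\]
Thus $x_0=x$ and $x_{m+1}=\frac12(x_m+S_mx_m)$. By \eqref{twoB},
$E=\sum_jb_jE_{S_j}$, so
\begin{equation}\label{Esum}
\sum_j\theta^jE_{S_j}(a)\le\tfrac32E(a).
\end{equation}
Lemma \ref{conv}(ii) and convexity then give
\begin{equation}\label{Ddelta}
D(S_jx_m,x_m)\lesssim\theta^{m-j}\delta_m,\qquad
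D(x_{m+1},x_m)\lesssim\delta_m .
\end{equation}
For $j\le m$ let $\Delta_{j,m}=\tau\Psi(x_j)-\tau\Psi(x_{m+1})$. The sequence
$\tau\Psi(x_m)$ is nonincreasing, so $\Delta_{j,m}\ge0$ and
\begin{equation}\label{tele}
\sum_{j\ge0}\Delta_{j,j+l}\le(l+1)\tau\Psi(x),\qquad l\ge0.
\end{equation}

\begin{lem}\label{energy}
$\sum_{m\ge0}\delta_m\lesssim\tau\Psi(x)$.
\end{lem}

\begin{proof}
Since $x_{m+1}$ is the midpoint of $x_m$ and $S_mx_m$,
\begin{equation}\label{mid}
\begin{split}
0&\le D(x_m,x_{m+1})+D(S_mx_m,x_{m+1})\\
&=\tau\Psi(x_m)+\tau\Psi(S_mx_m)-2\tau\Psi(x_{m+1})\le2\Delta_{m,m}.
\end{split}
\end{equation}
Let $j\le m$ and $l=m-j$. From \eqref{mid} and the triangle inequality we get
$d(x_m,S_mx_m)^2\lesssim\Delta_{m,m}$ and
\begin{equation}\label{chain}
d(x_j,x_m)^2\lesssim l\big(\tau\Psi(x_j)-\tau\Psi(x_m)\big).
\end{equation}
Lemma \ref{conv}(ii) and \eqref{mid} also give
\[
\tau\Psi(x_j)\ge\tau\Psi(S_mx_j)\ge\tau\Psi(S_mx_m)
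\ge\tau\Psi(x_j)-2\Delta_{j,m}.
\]
Hence \eqref{chain}, applied to $S_mx$ in place of $x$, yields
$d(S_mx_j,S_mx_m)^2\lesssim l\Delta_{j,m}$. For $a\in\{x_j,x_m\}$ we conclude
that $D(S_mx_j,a)\lesssim(l+1)\Delta_{j,m}$, and therefore
\begin{align*}
\la\psi[a],(1-S_m)x_j\ra
&=\tau\Psi(x_j)-\tau\Psi(S_mx_j)+D(S_mx_j,a)-D(x_j,a)\\
&\lesssim(l+1)\Delta_{j,m}.
\end{align*}
As $(1-S_j)x_m=2^{-l}(1-S_m)x_j$, the two choices of $a$ give
\[
E_{S_m}(x_j)\lesssim(l+1)\Delta_{j,m},\qquad
E_{S_j}(x_m)\lesssim2^{-l}(l+1)\Delta_{j,m}.
\]
By \eqref{tele} and $\frac12<\theta<1$,
\[
\sum_m\delta_m\lesssim\sum_{l\ge0}\big(\theta^l+(2\theta)^{-l}\big)(l+1)^2
\tau\Psi(x)\lesssim\tau\Psi(x).\qedhere
\]
\end{proof}

In case (A) put $F(a)=a$ and $s=\kappa=p$. In case (B) put $F(a)=g[a]$ for a real
$g\in C_c^\infty(0,\infty)$, let $s=2$, and let $\kappa$ be as in Lemma
\ref{doubling}. In both cases $\kappa>1$, and Lemmas \ref{conv}(i) and
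\ref{doubling}(ii) give
\begin{equation}\label{Fgain}
\|F(a+\eta(b-a))-F(a)\|_s^s\lesssim\eta^\kappa D(b,a),\qquad0<\eta\le1 .
\end{equation}

\begin{prop}\label{reduction}
For every integer $L\ge1$ and every $\eps>0$,
\[
\J_{3\eps}\big((F(M_nx))_{n\ge1}\big)\le
\J_\eps\big((F(x_{Lk}))_{k\ge0}\big)+C_L\,\eps^{-s}\tau\Psi(x).
\]
\end{prop}

\begin{proof}
By \eqref{Fgain}, \eqref{Ddelta} and Lemma \ref{energy},
\[
\sum_m\|F(x_m)-F(x_{L\lfloor m/L\rfloor})\|_s^s\le C_L\tau\Psi(x).
\]
In view of Lemma \ref{count}(i),(ii), it remains to prove
$\J_\eps(y)\lesssim\eps^{-s}\tau\Psi(x)$, where $y_n=F(M_nx)-F(x_m)$ for
$2^m\le n<2^{m+1}$.

Let $1\le l\le m$ and $j=m-l$. Put $z_i=S_j^ix_j$ and
$a_k=M_{k2^j}x=\frac1k\sum_{0\le i<k}z_i$. Since $x_{m+1}$ is the mean of the
$z_i$ with $i<2^{l+1}$,
\[
\sum_{0\le i<2^{l+1}}D(z_i,x_{m+1})
=\sum_{0\le i<2^{l+1}}\big(\tau\Psi(z_i)-\tau\Psi(x_{m+1})\big)
\le2^{l+1}\Delta_{j,m}.
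\]
By convexity, $D(a_k,x_{m+1})\le2\Delta_{j,m}$ for $2^l\le k<2^{l+1}$. Summing
over these $k$, we get $\sum_kD(z_k,a_k)\lesssim2^l\Delta_{j,m}$. Now
$a_{k+1}=a_k+(z_k-a_k)/(k+1)$, so \eqref{Fgain} gives
\begin{equation}\label{short}
\sum_{2^l\le k<2^{l+1}}\|F(a_{k+1})-F(a_k)\|_s^s
\lesssim2^{-(\kappa-1)l}\Delta_{m-l,m}.
\end{equation}

For $2^m\le n<2^{m+1}$ and $0\le l\le m$, let $n_l$ be the largest multiple of
$2^{m-l}$ not exceeding $n$. Put $y_n^{(l)}=F(M_{n_l}x)-F(M_{n_{l-1}}x)$ for
$1\le l\le m$, and $y_n^{(l)}=0$ for $l>m$. Then $y_n=\sum_{l\ge1}y_n^{(l)}$. On
the interval $[k2^j,(k+1)2^j)$, the sequence $y^{(l)}$ equals $0$ if $k$ is even
and $F(a_k)-F(a_{k-1})$ if $k$ is odd. Lemma \ref{count}(i),(ii) with
$\eps_l=\eps/(2l^2)$, together with \eqref{short} and \eqref{tele}, yields
\[
\J_\eps(y)\lesssim\eps^{-s}\sum_{l\ge1}l^{2s}(l+1)2^{-(\kappa-1)l}\tau\Psi(x)
\lesssim\eps^{-s}\tau\Psi(x).\qedhere
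\]
\end{proof}

We close the section with two facts used in both recursions below. Fix a function
$\chi:(0,\infty)\to[0,1]$ which vanishes on $(0,1]$, equals $1$ on $[2,\infty)$,
and all of whose positive powers are smooth. Put $h_\eps(t)=t\chi(t/\eps)$. For
$w\in L_2$ and $1\le q\le2$,
\begin{equation}\label{hprop}
\begin{gathered}
\|w-h_\eps[w]\|_\infty\le2\eps,\qquad
\|h_\eps[w]\|_q^q\le\eps^{q-2}\la w,h_\eps[w]\ra,\\
Q(h_\eps[w])\lesssim Q(w).
\end{gathered}
\end{equation}
The first two are scalar inequalities. The last is Proposition \ref{markov}, and
its constant does not depend on $\eps$ because $h_\eps[w]=\eps h_1[w/\eps]$.

Secondly, suppose that nonnegative numbers $A_0,\dots,A_{K+1}$ satisfy
\begin{equation}\label{rec}
A_{K+1}=0,\qquad A_k\le C_0\big(A_{k+1}+E(x_{Lk})\big),\qquad
C_0\theta^L\le\tfrac12 .
\end{equation}
Multiplying by $\theta^{-Lk}$, summing and using Lemma \ref{energy}, we obtain
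\begin{equation}\label{recsum}
\sum_k\theta^{-Lk}A_k\le2C_0\sum_k\delta_{Lk}\lesssim\tau\Psi(x).
\end{equation}

\section{Proof of Theorem \ref{jump}}\label{secjump}

We work in case (A), so $E=Q_p$. Let $x\in L_p$, $\mu=\|x\|_p^p$ and $q=p'$. By
Proposition \ref{reduction} and homogeneity, it suffices to find $L$, independent
of $x$, such that
\begin{equation}\label{goalA}
\J_6\big((x_{Lk})_{k\ge0}\big)\lesssim\mu .
\end{equation}

\subsection{The recursion}
Put $\xi_k=h_{1/16}[x_{Lk}]$, so that $\|\xi_k-x_{Lk}\|_\infty\le\frac18$. We have
$\xi_k=\varphi[x_{Lk}^{[p/2]}]$ with the admissible function
$\varphi(t)=h_{1/16}(t^{2/p})$. Hence $\xi_k\in L_2$, and Proposition
\ref{markov} and Lemma \ref{harnack} give $Q(\xi_k)\lesssim E(x_{Lk})$.

Fix $K$, let $r_{K+1}=0$, and define for $k=K,\dots,0$
\[
w_k=\xi_k-r_{k+1},\qquad u_k=h_1[w_k],\qquad r_k=r_{k+1}+u_k .
\]
Let $V=\sum_k\la w_k,u_k\ra$, which is finite. By \eqref{hprop},
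\begin{equation}\label{track}
\|x_{Lk}-r_k\|_\infty\le3,\qquad\sum_k\|u_k\|_t^t\le V\quad(1\le t\le2).
\end{equation}
In particular $\|r_0\|_1\le\sum_k\|r_{k+1}-r_k\|_1\le V$. By Lemma
\ref{count}(iii), \eqref{goalA} will follow once we prove $V\lesssim\mu$ uniformly
in $K$.

By \eqref{hprop}, the numbers $A_k=Q(r_k)+Q(w_k)$ satisfy the recursive inequality
in \eqref{rec} with a constant $C_0$ independent of $L$. We fix $L$ with
$C_0\theta^L\le\frac12$. Then \eqref{recsum} gives
\begin{equation}\label{eta}
\sum_k\eta_k\lesssim\mu,\qquad\text{where }\eta_k=\theta^{-Lk}Q(w_k).
\end{equation}

\subsection{The length estimate}
Let $R=\sum_k|\la u_k,x-x_{Lk}\ra|$. Telescoping $\frac12\|r_k\|_2^2$ and using
\eqref{track}, we get
\[
V+\tfrac12\|r_0\|_2^2=\sum_k\la u_k,\xi_k\ra+\tfrac12\sum_k\|u_k\|_2^2
\le\la r_0,x\ra+R+\tfrac18V+\tfrac12V .
\]
Cutting the singular values of $x$ at $\frac18$ gives
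\[
\la r_0,x\ra\le\tfrac18\|r_0\|_1+\tfrac12\|r_0\|_2^2
+\tfrac12\|x\one_{(1/8,\infty)}(|x|)\|_2^2
\le\tfrac18V+\tfrac12\|r_0\|_2^2+C\mu .
\]
Therefore
\begin{equation}\label{VR}
V\lesssim\mu+R .
\end{equation}

\subsection{Estimate of $R$}
Fix $k$, and write $m=Lk$ and $u=u_k$. The function $h_1^{q/2}$ is admissible, so
Lemma \ref{harnack} and Proposition \ref{markov} give
\[
E(u^{[q-1]})\approx Q(u^{[q/2]})\lesssim Q(w_k)=\theta^m\eta_k .
\]
Let $j<m$, and let $S_j^*$ be the adjoint of $S_j$, a contraction of $L_q$. Put
$v=S_j^*u-u$. By \eqref{rx}, the function
$t\mapsto\|u+tv\|_q^2-(q-1)t^2\|v\|_q^2$ is convex. We compare its value at $1$
with its tangent at $0$, and use $\|u+v\|_q\le\|u\|_q$ and \eqref{Esum}:
\[
(q-1)\|v\|_q^2\le-2\|u\|_q^{2-q}\la v,u^{[q-1]}\ra
=2\|u\|_q^{2-q}E_{S_j}(u^{[q-1]})
\lesssim\|u\|_q^{2-q}\theta^{m-j}\eta_k .
\]
Thus
\[
\|u-S_j^*u\|_q\lesssim\theta^{(m-j)/2}\big(\|u\|_q^q+\eta_k\big)^{1/q}.
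\]
By \eqref{Ddelta} and Lemma \ref{conv}(i), we also have
$\|x_{i+1}-x_i\|_p^p\lesssim\delta_i$ and
$\|x_m-S_jx_m\|_p^p\lesssim\theta^{m-j}\delta_m$. Hence
\begin{align*}
|\la u,(1-S_j)x_j\ra|
&\le\|u-S_j^*u\|_q\|x_j-x_m\|_p+\|u\|_q\|x_m-S_jx_m\|_p\\
&\lesssim\theta^{(m-j)/p}\big(\|u\|_q^q+\eta_k\big)^{1/q}
\sum_{i=j}^m\delta_i^{1/p}.
\end{align*}
Now $x-x_m=\frac12\sum_{j<m}(1-S_j)x_j$. For each value of $l=m-j$ we sum over $k$
by H\"older's inequality. With \eqref{track}, \eqref{eta} and Lemma \ref{energy},
this gives
\[
R\lesssim\sum_{l\ge1}(l+1)\theta^{l/p}\,(V+\mu)^{1/q}\mu^{1/p}
\lesssim(V+\mu)^{1/q}\mu^{1/p}.
\]
By \eqref{VR}, $V+\mu\lesssim(V+\mu)^{1/q}\mu^{1/p}$. Hence $V\lesssim\mu$, and
Theorem \ref{jump} is proved.\qed

\section{Proof of Theorem \ref{band}}\label{secband}

We work in case (B). Choose $\gamma\in C_c^\infty(0,\infty)$ with $\gamma\ge0$ and
$\gamma>0$ on $[1,3]$, and define $\beta\in C_c^\infty(0,\infty)$ by
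\begin{equation}\label{beta}
\psi(t+\beta(t))=\psi(t)+\gamma(t).
\end{equation}
After multiplying $\gamma$ by a small constant, we have $\gamma\le1$,
$|\gamma'|\le\frac14$ and $0\le\beta\le1$. Define $g$ and $\Gamma$ by
\begin{equation}\label{defg}
g(t-\gamma(t))=\gamma(t),\qquad\Gamma(t)=\int_0^{|t|}\gamma .
\end{equation}
Then $g\in C_c^\infty(0,\infty)$, $0\le g\le1$, and $g>0$ on $[1,2]$. By
\eqref{klein},
\begin{equation}\label{DGamma}
|D_\Gamma(b,a)|\le\tfrac18\|b-a\|_2^2,\qquad|D_\Gamma(b,a)|\lesssim D(b,a).
\end{equation}

\subsection{Bounded perturbations of the energy}

\begin{lem}\label{perturb}
Let $a,r\in L_2$ with $\|r\|_\infty\le2$, and let $m\ge0$. Then
\[
Q(\gamma[a+r])+\theta^m\big|\la\gamma[a+r],(1-S_m)a\ra\big|\lesssim E(a)+Q(r).
\]
\end{lem}

\begin{proof}
Put $b=a+r$ and $A=E(a)+Q(r)$. We first show, assuming only $\|r\|_\infty\le3$,
that
\begin{equation}\label{psibound}
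E(b)+\theta^m\big|\la\psi[b],(1-S_m)a\ra\big|\lesssim A .
\end{equation}
Lemma \ref{conv}(iii) with $v=\eta(S_jz-z)$ reads
\begin{equation}\label{young}
\eta\la\psi[b],(1-S_j)^2z\ra\le E_{S_j}(b)+D\big(b+\eta(S_jz-z),b\big).
\end{equation}
Take $z=b$ and $\eta=2$, multiply by $\theta^j$ and sum. By \eqref{defB},
\eqref{Esum} and Lemma \ref{doubling}(ii),
\[
2E(b)\le\tfrac32E(b)+C\sum_j\theta^jD(S_jb,b).
\]
Lemmas \ref{conv} and \ref{doubling}(i) give
\[
D(S_jb,b)\lesssim D(S_ja+S_jr,S_ja+r)+D(S_ja+r,a+r)
\lesssim\|S_jr-r\|_2^2+E_{S_j}(a).
\]
So $E(b)\lesssim A$ by \eqref{sector} and \eqref{Esum}. Next take $z=a$ and
$\eta=\pm1$ in \eqref{young}. By Lemma \ref{doubling} and \eqref{Esum},
\[
\big|\la\psi[b],(1-S_j)^2a\ra\big|\lesssim E_{S_j}(b)+D(S_ja+r,a+r)
\lesssim\theta^{-j}A .
\]
Since $2\theta>1$, the second identity in \eqref{twoB} completes the proof of
\eqref{psibound}.

Now let $\|r\|_\infty\le2$. The functions $\gamma\circ\psi^{-1}$ and
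$\beta\circ\psi^{-1}$ are admissible. By Proposition \ref{markov} and
\eqref{Qpsi},
\[
Q(\gamma[b])+Q(\beta[b])\lesssim Q(\psi[b])\le E(b)\lesssim A .
\]
Thus $r'=r+\beta[b]$ satisfies $\|r'\|_\infty\le3$ and $Q(r')\lesssim A$. By
\eqref{beta}, $\gamma[b]=\psi[a+r']-\psi[a+r]$. It remains to apply
\eqref{psibound} to $r$ and to $r'$.
\end{proof}

\subsection{The recursion and its length}
Let $x\in L_2$ and $0<\eps\le\frac12$. Fix $K$, let $r_{K+1}=0$, and define for
$k=K,\dots,0$
\[
w_k=\gamma[x_{Lk}+r_{k+1}]-r_{k+1},\qquad u_k=h_\eps[w_k],\qquad
r_k=r_{k+1}+u_k .
\]
By \eqref{hprop},
\begin{equation}\label{close}
\|\gamma[x_{Lk}+r_{k+1}]-r_k\|_\infty=\|w_k-u_k\|_\infty\le2\eps .
\end{equation}
In particular $\|r_k\|_\infty\le2$. By \eqref{hprop} and Lemma \ref{perturb}, the
numbers $A_k=Q(r_k)$ satisfy the recursive inequality in \eqref{rec}, with $C_0$
independent of $L$ and $\eps$. We fix $L$ with $C_0\theta^L\le\frac12$ and obtain
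\begin{equation}\label{Qr}
\sum_k\theta^{-Lk}Q(r_k)\lesssim\tau\Psi(x).
\end{equation}

We claim that
\begin{equation}\label{lengthB}
V:=\sum_k\la w_k,u_k\ra\lesssim\tau\Psi(x).
\end{equation}
Consider the potential $W(a,r)=\frac12\|r\|_2^2-\tau\Gamma(a+r)$. By
\eqref{DGamma} and \eqref{hprop}, each step of the recursion lowers it:
\[
W(x_{Lk},r_k)-W(x_{Lk},r_{k+1})\le-\la w_k,u_k\ra+\tfrac58\|u_k\|_2^2
\le-\tfrac38\la w_k,u_k\ra .
\]
Next let $Lk\le m<L(k+1)$ and $r=r_{k+1}$. By \eqref{DGamma}, Lemma
\ref{perturb}, Lemma \ref{doubling}(i) and \eqref{Ddelta},
\begin{align*}
|W(x_m,r)-W(x_{m+1},r)|
&\lesssim\big|\la\gamma[x_m+r],(1-S_m)x_m\ra\big|+D(x_{m+1}+r,x_m+r)\\
&\lesssim\delta_m+\theta^{-m}Q(r_{k+1}).
\end{align*}
We add these inequalities over all $k$ and $m$. Lemma \ref{energy} and \eqref{Qr}
give
\[
\tfrac38V\le W(x_{L(K+1)},0)-W(x,r_0)+C\tau\Psi(x).
\]
The first term on the right is nonpositive. For the second, \eqref{DGamma} and
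$\Gamma+\gamma^2\lesssim\Psi$ give
\[
-W(x,r_0)\le\tau\Gamma(x)+\la\gamma[x],r_0\ra-\tfrac38\|r_0\|_2^2
\le\tau\Gamma(x)+\|\gamma[x]\|_2^2\lesssim\tau\Psi(x).
\]
This proves \eqref{lengthB}. By \eqref{hprop},
$\sum_k\|u_k\|_1\lesssim\eps^{-1}\tau\Psi(x)$.

\subsection{End of the proof}
For $b=x_{Lk}+r_{k+1}$ we have $b-\gamma[b]=x_{Lk}-w_k$, so
$\gamma[b]=g[x_{Lk}-w_k]$ by \eqref{defg}. The elements $w_k$ and $u_k$ are
bounded. Thus \eqref{close} and \eqref{oplip} give
\[
\|g[x_{Lk}-u_k]-r_k\|_\infty\le C\eps,\qquad
\|g[x_{Lk}]-g[x_{Lk}-u_k]\|_1\lesssim\|u_k\|_1 .
\]
Hence $r_k'=r_k+g[x_{Lk}]-g[x_{Lk}-u_k]$ is within $C\eps$ of $g[x_{Lk}]$ in
$L_\infty$, and
\[
\|r_0'\|_1+\sum_{k<K}\|r_{k+1}'-r_k'\|_1\lesssim\sum_k\|u_k\|_1
\lesssim\eps^{-1}\tau\Psi(x).
\]
Lemma \ref{count}(iii) yields
$\J_{2C\eps}((g[x_{Lk}])_k)\lesssim\eps^{-2}\tau\Psi(x)$. After dividing $\eps$ by
a constant, Proposition \ref{reduction} gives Theorem \ref{band}.\qed

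\section{Proof of Theorem \ref{main} and Corollary \ref{stein}}\label{secmain}

\begin{proof}[Proof of Theorem \ref{main}\emph{(ii)} for $p>2$]
Fix $r\in(p,p_1)$ and $0\ne x\in L_p$. For $j\in\Z$, cut the singular values of
$x$ at $2^j$, and apply Theorem \ref{jump} to the two parts with the exponents $2$
and $r$. This gives $\J_{2^j}((M_nx)_n)\lesssim\mu_j$, where
\[
\mu_j=\tau\big(\min(|2^{-j}x|^2,|2^{-j}x|^r)\big),\qquad
\sum_j2^{jp}\mu_j\lesssim\|x\|_p^p .
\]
Lemma \ref{count}(iv) provides corresponding projections $f_j$ with
$\tau(f_j)\lesssim\mu_j$. The projections $e_j=\bigvee_{i\ge j}f_i$ decrease to
$0$, and $\sum_j2^{jp}\tau(e_j)\lesssim\|x\|_p^p$. Put $\pi_j=e_{j-1}-e_j$.

Let $y$ be $|M_nx|$ or $|(M_nx)^*|$. Then $\|ye_j^\perp\|_\infty\le2^j$ for all
$j$. So $y$ is supported by $\sum_j\pi_j$, and
\[
\|\pi_iy\pi_j\|_\infty\le2^{\min(i,j)}=2^{i/2}\,2^{-|i-j|/2}\,2^{j/2}.
\]
The matrix $(2^{-|i-j|/2})$ is bounded on $\ell_2(\Z)$. Hence the compressions of
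$y$ by $\sum_{|j|\le J}\pi_j$ are at most $a:=C\sum_j2^j\pi_j$. Letting
$J\to\infty$ gives $y\le a$. Finally $\|a\|_p\lesssim\|x\|_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\emph{(ii)} for $p<2$]
We first note that for arbitrary projections $e_j$,
\begin{equation}\label{proj}
\Big\|\sum_{j\in\Z}2^je_j\Big\|_p^p\lesssim\sum_{j\in\Z}2^{jp}\tau(e_j).
\end{equation}
Indeed, the terms with $j\le J$ have total norm at most $2^{J+1}$. So the spectral
projection of the sum for $(2^{J+1},\infty)$ has trace at most
$\sum_{j>J}\tau(e_j)$, and we sum these bounds against $2^{Jp}$.

Fix $\rho\in(p_0,p)$ and $0<\alpha<2-2/p$, and let $g$ be as in Theorem
\ref{band}. Let $0\neq x\in L_p\cap L_2$, and put
\[
\mu_j=\tau\big(\min(|2^{-j}x|^2,|2^{-j}x|^\rho)\big),\qquad\text{so that}\quad
\sum_j2^{jp}\mu_j\lesssim\|x\|_p^p .
\]
Apply Theorem \ref{band} to $2^{-j}x$ with $\eps=2^{-l}$, then Lemma
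\ref{count}(iv), and take successive suprema in $l$. We obtain projections
$0=e_{j,0}\le e_{j,1}\le\cdots$ such that
\[
\tau(e_{j,l})\lesssim4^l\mu_j,\qquad\|ye_{j,l}^\perp\|_\infty\le2^{-l},
\]
whenever $y=g[2^{-j}z]$ and $z$ is one of the operators $M_nx$ or $(M_nx)^*$.
Write $y=\sum_{l\ge1}y(e_{j,l}-e_{j,l-1})$. The Cauchy--Schwarz inequality with
weights $2^{\alpha l}$ gives
\[
g(2^{-j}|z|)^2=|y|^2\le C\sum_{l\ge1}2^{(\alpha-2)l}e_{j,l}.
\]
Since $g>0$ on $[1,2]$, we have $t\lesssim\sum_j2^jg(2^{-j}t)^2$ for $t>0$.
Therefore
\[
|z|\le a:=C\sum_{l\ge1}2^{(\alpha-2)l}\sum_{j\in\Z}2^je_{j,l},
\]
and \eqref{proj} gives
$\|a\|_p\lesssim\sum_l2^{(\alpha-2+2/p)l}\|x\|_p\lesssim\|x\|_p$.

For general $x\in L_p$, approximate $x$ by elements of $L_p\cap L_2$ and take a
weak limit point of their majorants. This is a majorant for $x$, because the
modulus is continuous on $L_p$ and the positive cone is weakly closed.
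\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\emph{(i)} and \emph{(iii)}]
For $p\ne2$, assertion (i) follows from (ii) and \eqref{factor}. For $p=2$ it
follows by complex interpolation.

By the mean ergodic theorem, $M_nx$ converges in $L_p$. A bound in $L_\infty$
passes to limits in $L_p$, so for (iii) it suffices to check the corresponding
Cauchy property. For $p\ge2$ it is given by Theorem \ref{jump} and Lemma
\ref{count}(v).

Let $p<2$ and $0<\delta<1$. For $k\ge1$ choose $x^{(k)}\in L_p\cap L_2$ with
$\|x-x^{(k)}\|_p\le4^{-k}\delta$. Let $a_k$ be the majorant given by (ii) for
$x-x^{(k)}$, and put $e_k=\one_{[0,2^{-k}]}(a_k)$. Then
$\tau(e_k^\perp)\lesssim2^{-k}\delta$, and \eqref{factor} gives
$\|e_kM_n(x-x^{(k)})e_k\|_\infty\le2^{-k}$ for all $n$. By the case $p=2$, there
are projections $f_k$ with $\tau(f_k^\perp)\le2^{-k}\delta$ and
$\|(M_nx^{(k)}-M_mx^{(k)})f_k\|_\infty\to0$. Then $e=\bigwedge_k(e_k\wedge f_k)$
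satisfies $\tau(e^\perp)\lesssim\delta$ and $\|e(M_nx-M_mx)e\|_\infty\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stein}]
We use a variant of Stein's interpolation argument \cite{St}. By duality, each
$T_t$ satisfies \eqref{H} with $\{p_0,p_1\}=\{r,r'\}$. By interpolation, the
semigroup is strongly continuous on $L_p$ for $p_0<p<p_1$. Put
$A_t=t^{-1}\int_0^tT_s\,ds$. Since $A_{nh}=M_n(T_h)A_h$, Theorem \ref{main}(i)
bounds every finite family $(A_tx)$ with rational $t$. By continuity,
\begin{equation}\label{cont}
\|(A_tx)_{t>0}\|_{L_p(\M;\ell_\infty)}\lesssim\|x\|_p,\qquad p_0<p<p_1 .
\end{equation}

Fix an integer $N\ge1$ and $k\in C_c^\infty(-\frac12,\frac12)$ with $\int k=1$ and
$\int s^jk(s)\,ds=0$ for $1\le j<N$. For $l\ge0$ put $k_l(s)=2^lk(2^l(s-1))$ and
\[
P_{l,t}=\int k_l(s)T_{ts}\,ds=-\int sk_l'(s)A_{ts}\,ds .
\]
By \eqref{cont}, the map $x\mapsto(P_{l,t}x)_{t>0}$ has norm $O(2^l)$ from $L_p$
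to $L_p(\M;\ell_\infty)$ for all $p_0<p<p_1$.

On $L_2$ write $T_t=e^{-tH}$ with $H\ge0$. Then $P_{l+1,t}-P_{l,t}=\phi_l(tH)$,
where by Taylor's formula
\[
|\phi_l(\lambda)|+\lambda|\phi_l'(\lambda)|\lesssim2^{-Nl}\lambda e^{-\lambda/4}.
\]
For $y_t=\phi_l(tH)x$, integrating the derivative of $y_s^*y_s$ gives
\[
|y_t|^2\le\int_0^\infty\big(|y_s|^2+|sy_s'|^2\big)\frac{ds}s ,
\]
and likewise for $y_t^*$. By the spectral theorem, the right side has trace
$O(4^{-Nl}\|x\|_2^2)$. Taking square roots and using \eqref{factor}, we get
$\|(y_t)_t\|_{L_2(\M;\ell_\infty)}\lesssim2^{-Nl}\|x\|_2$.

Given $p$, interpolate between $2$ and an exponent of $(p_0,p_1)$ lying beyond
$p$, and choose $N$ large. The maps $x\mapsto(P_{l+1,t}x-P_{l,t}x)_{t>0}$ then
have norm $O(2^{-l})$ from $L_p$ to $L_p(\M;\ell_\infty)$. Since
$P_{l,t}x\to T_tx$ as $l\to\infty$, summing over $l$ completes the proof.
\end{proof}

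\end{document}
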